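\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{main}{Main Theorem}
\numberwithin{equation}{section}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\Sec}{Sec}
\DeclareMathOperator{\tr}{tr}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}

\begin{document}

\title[The regularity conjecture up to an absolute constant]{The Eisenbud--Goto bound for smooth varieties holds up to an absolute constant factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\subset\PP^N$ be a smooth nondegenerate complex projective variety of dimension $n$, codimension $e$ and degree $d$. The Eisenbud--Goto conjecture predicts that $\reg X\le d-e+1$. The general bounds of Mumford, Bertram--Ein--Lazarsfeld and Kwak--Park have order $\min(n,e)\,d$. We remove the dependence on the dimension: $\reg X\le 7d$ and $\reg X\le 28(d-e+1)$ for every $X$.

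The proof uses a generic projection onto $\PP^n$, but no information about its fibers. The projection reduces the problem to a curvature bound for the conormal bundle. We obtain this bound from a Monge--Amp\`ere type equation involving the second Chern form, whose solvability follows from a count of secant lines.
\end{abstract}

\maketitle

\section{Introduction}

Let $X\subset\PP^N$ be a nondegenerate complex projective variety of dimension $n\ge1$, codimension $e\ge1$ and degree $d$. One says that $X$ is $k$-regular if
\[
H^j(\PP^N,\cI_X(k-j))=0\qquad\text{for all } j\ge1,
\]
and $\reg X$ is the least such $k$. The ideal of a $k$-regular variety is generated in degrees at most $k$, and its $i$-th syzygies in degrees at most $k+i$. Eisenbud and Goto \cite{EG} conjectured that
\[
\reg X\le d-e+1 .
\]
For singular varieties no polynomial in $d$ bounds the regularity, by McCullough and Peeva \cite{MP}. For smooth varieties the question is open.

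The conjecture holds for curves \cite{GLP} and for smooth surfaces \cite{P,L1}. Kwak \cite{K1,K2} proved it for smooth varieties of dimension $3,4,5,6$ up to the additive errors $1,4,10,20$; see also \cite{R,CCG,NP}. These results in dimension at least two rest on an analysis of the fibers of a generic projection to $\PP^{n+1}$, and such fibers become very complicated as $n$ grows \cite{BE}. For smooth varieties of arbitrary dimension one has Mumford's bound $(n+1)(d-2)+2$ \cite{BM}, the bound $\min(e,n+1)(d-1)+1$ of Bertram, Ein and Lazarsfeld \cite{BEL}, and, for $e\ge2$, the bound $n(d-2)+1$ of Kwak and Park \cite{KP}. In terms of the degree alone these give a quadratic estimate. Our purpose is to show that the linear growth predicted by the conjecture is correct, uniformly in the dimension.

\begin{main}
If $X$ is smooth, then
\[
\reg X\le 7d\qquad\text{and}\qquad \reg X\le 28\,(d-e+1).
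\]
\end{main}

We do not obtain the conjectured constant $1$. The more precise Theorem \ref{t:main} shows that the coefficient of $d$ tends to $2$ as $d/n\to\infty$.

The proof has three steps. Let $\cN=N_{X/\PP^N}(-1)$ and $M=\cN^*$. Let $a(X)$ be the least positive integer $a$ such that each of the bundles $\bigwedge^qM\otimes\cO_X(a)$, $1\le q\le e$, has a Nakano positive metric.

In \S2 we show that $\reg X\le d-1+a(X)$. After a base change, a projection $X\to\PP^n$ splits into $d$ sections of a projective bundle. We compare the ideal of $X$ with the product of the ideals of these sections. The model is the treatment of subspace arrangements and products of linear ideals in \cite{DS,CH}.

In \S3 we bound $c_2(\cN)$ on every subvariety of $X$, when $e\ge n-1$. The bound improves as the dimension of the subvariety grows, and this is what cancels the dimension. It comes from Zak's theory of tangent and secant varieties \cite{Z} and the Khovanskii--Teissier inequalities.

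In \S4 we bound $a(X)$. The classical curvature estimates of Skoda and Demailly \cite{Sk,D} use up to $\min(n,e)$ copies of $\det\cN$. We show that one copy suffices, apart from an error controlled by the second Chern form. A theorem of Fang and Ma \cite{FM} turns the numerical bound of \S3 into a pointwise bound on this error. The steps are assembled in \S5.

\section{Basic background}

From now on $X$ is smooth, irreducible and nondegenerate, and $H$ is the hyperplane class. Subvarieties are irreducible. We write $T_x\subset\PP^N$ for the embedded tangent space of $X$ at $x$. A hat denotes an affine cone, or a lift of a point to $\CC^{N+1}$. The bundle $\cN$ has fibers $\CC^{N+1}/\widehat T_x$. It is globally generated, and $c_1(\cN)=K_X+(n+1)H$. We will often use that $d\ge e+1$.

\begin{lemma}[Grauert--Riemenschneider \cite{GR}]\label{l:GR}
Let $x\colon Y\to Z$ be a surjective, generically finite morphism of smooth projective varieties, and let $E$ be a Nakano positive bundle on $Z$. Then $H^j(Y,K_Y\otimes x^*E)=0$ for $j\ge1$.
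\end{lemma}

Indeed, $x^*E$ is Nakano semipositive everywhere and Nakano positive on a dense open set.

A real $(j,j)$-form is \emph{strongly positive} if at each point it lies in the closed convex cone generated by products of $j$ forms $\sqrt{-1}\,\theta\wedge\bar\theta$, with $\theta$ of type $(1,0)$. The next statement is a special case of the numerical criterion of \cite{FM}, which extends work of Chen, Datar--Pingali and Song \cite{C,DP,So}.

\begin{theorem}[Fang--Ma]\label{t:FM}
Let $Z$ be a connected compact K\"ahler manifold of dimension $n\ge2$, with a K\"ahler class $\alpha$ and a K\"ahler form $\rho$. Let $\Psi=\Psi_1+\dots+\Psi_n$, where $\Psi_j$ is a smooth closed real $(j,j)$-form and $\Psi_j-\varepsilon\rho^j$ is strongly positive for some $\varepsilon>0$. Suppose that
\[
\int_Z(1-\Psi)\exp\alpha=0,\qquad \int_W(1-\Psi)\exp\alpha>0
\]
for every proper subvariety $W\subset Z$. Then there is a K\"ahler form $\omega\in\alpha$ with
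\[
\frac{\omega^n}{n!}=\sum_{j=1}^n\Psi_j\wedge\frac{\omega^{n-j}}{(n-j)!}.
\]
\end{theorem}

For a subvariety $Z\subset X$, let $S(Z,X)$ be the join of $Z$ and $X$, and let $T(Z,X)=\bigcup_{z\in Z}T_z$. By Terracini's lemma, $\dim S(Z,X)=\dim\langle T_zZ,T_y\rangle$ for general $z\in Z$ and $y\in X$.

\begin{theorem}[Zak {\cite[Chapters I and II]{Z}}]\label{t:Zak}
\leavevmode
\begin{enumerate}
\item[(a)] Either $T(Z,X)=S(Z,X)$, or $\dim S(Z,X)=\dim Z+n+1$.
\item[(b)] If $\Sec X\ne\PP^N$, then $\dim\Sec X\ge\frac32n+1$.
\end{enumerate}
\end{theorem}

Let $\tau_y\colon\PP^N\dashrightarrow\PP^{e-1}$ be the projection from $T_y$. The proof of (b) below follows Zak's argument for the superadditivity of secant defects.

\begin{lemma}\label{l:four}
Suppose that $e\ge n-1$.
\begin{enumerate}
\item[(a)] For general $y\in X$ we have $\dim\tau_y(X)\ge\min(n-2,n/2)$.
\item[(b)] Four general tangent spaces of $X$ have no common point.
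\end{enumerate}
\end{lemma}

\begin{proof}
By Terracini's lemma, $\dim\tau_y(X)=\dim\Sec X-n-1$. So (a) follows from Theorem \ref{t:Zak}(b).

For (b), suppose first that $\Sec X=\PP^N$. Then two general tangent spaces meet in dimension $n-e\le1$. No point lies on all tangent spaces, because $X$ is not a cone. Hence two more general tangent spaces make the intersection empty.

Suppose now that $\Sec X\neq\PP^N$. Consider the addition map $(\widehat X\setminus0)^2\to\CC^{N+1}$. Let $F$ be a component of the fiber over a general point $u$ of the image, and let $L\subsetneq\CC^{N+1}$ be the tangent space to the image at $u$. By generic smoothness $F$ is smooth. At each $(\hat z,\hat z')\in F$ we have $\widehat T_z+\widehat T_{z'}=L$, and the first projection maps the tangent space of $F$ onto $\widehat T_z\cap\widehat T_{z'}$. Let $Z\subset X$ be the closure of the set of these points $z$. For a general point of $F$ we get $T_z\cap T_{z'}\subset T_zZ$.

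Now $T(Z,X)$ lies in the proper linear subspace defined by $L$, while $S(Z,X)\supset X$ does not. By Theorem \ref{t:Zak}(a) and Terracini's lemma, $T_zZ\cap T_y=\varnothing$ for general $y\in X$. So some three tangent spaces have no common point. This is an open condition on triples.
\end{proof}

\section{Generic projection and the conormal bundle}

\begin{proposition}\label{p:red}
$\reg X\le d-1+a(X)$.
\end{proposition}

\begin{proof}
Put $a=a(X)$ and $k=d-1+a$, and fix $j\ge1$. We must show that $H^j(\cI_X(k-j))=0$. All tensor products of complexes below are derived.

\emph{Step 1: splitting the projection.}
Let $\Lambda=\PP^{e-1}$ be a general linear subspace. It gives a finite morphism $X\to\PP^n$ of degree $d$, which is flat because $X$ is smooth. The blow-up of $\PP^N$ along $\Lambda$ is the $\PP^e$-bundle $B=\PP(\cO(1)\oplus\cO^{e})$ over $\PP^n$. Its tautological bundle $\xi$ is the pullback of $\cO_{\PP^N}(1)$.

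Let $g\colon Y\to\PP^n$ be a projective resolution of the Galois closure of $X\to\PP^n$. There are morphisms $x_1,\dots,x_d\colon Y\to X$ over $\PP^n$ which list the points of a general fiber. Each $x_i$ is surjective and generically finite, and $x_i^*\cO_X(1)=g^*\cO(1)=:\cO_Y(1)$. Put $B'=B\times_{\PP^n}Y$, with projections $\pi\colon B'\to Y$ and $f\colon B'\to\PP^N$. Let
\[
\Omega=\omega_{B'/B}=\pi^*\bigl(K_Y(n+1)\bigr).
\]
The Jacobian section and the trace map exhibit $\cO_B$ as a direct summand of the derived direct image of $\Omega$. Therefore $\cO_{\PP^N}$ is a direct summand of $Rf_*\Omega$.

The scheme $X'=f^{-1}X=X\times_{\PP^n}Y$ is finite and flat over $Y$, so it has codimension $e$ in $B'$. Its ideal sheaf $\cI$ thus equals $Lf^*\cI_X$. By the projection formula it suffices to prove
\begin{equation}\label{e:goal}
H^j(B',\cI\otimes P)=0,\qquad\text{where } P=\Omega\otimes\xi^{k-j}.
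\end{equation}

Let $\Gamma_i\subset B'$ be the section of $\pi$ given by $x_i$. Let $t\in H^0(\xi\otimes\pi^*\cO_Y(-1))$ and $z_1,\dots,z_e\in H^0(\xi)$ be the fiber coordinates. As $t$ has no zero on $X'$, the section $\Gamma_i$ is cut out by $e$ equations
\[
z_l-\zeta_{il}\,t\in H^0(B',\xi),\qquad \zeta_{il}\in H^0(\cO_Y(1)),\quad 1\le l\le e.
\]
Put $\cJ_0=\cO_{B'}$ and $\cJ_i=\cI_{\Gamma_1}\otimes\dots\otimes\cI_{\Gamma_i}$. Tensoring the Koszul resolutions, we represent $\cJ_i$ by a complex whose term in homological degree $p\ge0$ is a sum of copies of $\xi^{-i-p}$.

\emph{Step 2: $H^j(\cJ_d\otimes P)=0$.}
Since $k\ge d$, it is enough to show that $H^s(\Omega\otimes\xi^m)=0$ for $1\le s\le N$ and $m\ge-s$. If $m\ge0$, then $R\pi_*\xi^m$ is a sum of bundles $\cO_Y(l)$ with $l\ge0$, and Lemma \ref{l:GR} applies. If $-e\le m<0$, then $R\pi_*\xi^m=0$. If $m<-e$, then $s>e$ and only $R^e\pi_*\xi^m$ is nonzero. It is a sum of bundles $\cO_Y(-l)$ with $l\le -m-e\le n$. The groups $H^{s-e}(K_Y(n+1-l))$ again vanish by Lemma \ref{l:GR}.

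\emph{Step 3: the map $H^j(\cI\otimes\cJ_d\otimes P)\to H^j(\cI\otimes P)$ is zero.}
Over a dense open subset of $Y$, the scheme $X'$ is the disjoint union of the $\Gamma_i$. Since $X'$ is flat over $Y$, a function vanishing on all the $\Gamma_i$ vanishes on $X'$. So multiplication gives a morphism $\cJ_d\to\cI$.

The natural map $\cI\otimes\cJ_d\to\cI$ and the composite $\cI\otimes\cJ_d\to\cJ_d\to\cI$ go from a complex in nonpositive cohomological degrees to a sheaf. They are therefore determined by their effect on $\mathcal H^0$, where both are multiplication of functions. Thus they coincide, and Step 2 gives the claim.

\emph{Step 4: the same map is surjective.}
In view of the triangles $\cJ_i\to\cJ_{i-1}\to\cJ_{i-1}\otimes\cO_{\Gamma_i}$, it suffices to show that
\[
H^j(\cI\otimes\cJ_{i-1}\otimes P\otimes\cO_{\Gamma_i})=0\qquad(1\le i\le d).
\]
Identify $\Gamma_i$ with $Y$, so that $\xi$ restricts to $\cO_Y(1)$. The homology sheaves of $\cI_X\otimes\cO_X$ are the bundles $\bigwedge^qN_{X/\PP^N}^*=(\bigwedge^qM)(-q)$, in degree $q-1$, for $1\le q\le e$. Those of $\cI\otimes\cO_{\Gamma_i}$ are their pullbacks by $x_i$. Hence it is enough to know that, for $p\ge0$ and $q\ge1$,
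\[
H^s\bigl(Y,K_Y\otimes x_i^*(\textstyle\bigwedge^qM)\otimes\cO_Y(m)\bigr)=0,
\]
where $s=j+p+q-1\ge1$ and
\[
m=(n+1)+(k-j)-(i-1+p)-q=k+1-i+(n-s).
\]
We may assume that $s\le n$. Then $m\ge k+1-d=a$, and Lemma \ref{l:GR} gives the vanishing.

Steps 3 and 4 together prove \eqref{e:goal}.
\end{proof}

\section{Chern numbers of the normal bundle along subvarieties}

For a subvariety $W\subset X$ of dimension $w$, and $0\le j\le w$, put
\[
\gamma_j(W)=\frac{c_j(\cN)\cdot H^{w-j}\cdot W}{\deg W}\ \ge 0 .
\]
The quantity that we will need is
\[
\Phi(X)=\sup\{\,2w(w-1)\gamma_2(W)\ :\ W\subset X,\ w=\dim W\ge2\,\},
\]
with $\Phi(X)=0$ if $n=1$.

A point of the blow-up of $X\times X$ along the diagonal determines two points $x,y\in X$ and a line through them. Let $\Sigma_W$ be the total space of this family of lines, restricted to $x\in W$. It is irreducible of dimension $n+w+1$. Let $h$ and $\sigma$ be the pullbacks of $H$ by the point $x$ and by the moving point $u$ of the line. Both classes are nef. Put
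\[
\mu_j=\mu_j(W)=\frac{\sigma^{n+1+j}\,h^{w-j}}{\deg W}\ \ge0\qquad(0\le j\le w).
\]
The following lemma is a form of the classical double point formula.

\begin{lemma}\label{l:mu}
We have $\mu_0=d-1$ and $\mu_{j-1}-\mu_j=\gamma_j(W)$ for $1\le j\le w$. In particular $\gamma_2(W)\le d-1$, and $(d-1)H-c_1(\cN)$ is nef.
\end{lemma}

\begin{proof}
Let $E\subset\Sigma_W$ be the preimage of the exceptional divisor, and let $D$ be the section $u=y$. The linear forms on the line that vanish at $y$ form a line bundle of class $h-E$. So $D=\sigma-h+E$, that is, $h-\sigma=E-D$.

The divisor $E$ maps birationally onto $\{(x,u):x\in W,\ u\in T_x\}$. Hence $E\cdot\sigma^{n+j}h^{w-j}=\gamma_j(W)\deg W$. On $D$ the class $\sigma$ is pulled back from the second factor $X$. So $D\cdot\sigma^{n+j}h^{w-j}$ equals $d\deg W$ for $j=0$, and is zero for $j\ge1$.

Multiplying $h-\sigma=E-D$ by $\sigma^{n+j}h^{w-j}$ and using $h^{w+1}=0$ gives the two formulas. They imply $\gamma_j(W)\le d-1$ for $j\ge1$. The nefness is the case $j=w=1$.
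\end{proof}

The next lemma shows that $\mu_j$ stays large for many steps.

\begin{lemma}\label{l:low}
Suppose that $e\ge n-1$ and $w\ge 8$, and put $J=\lfloor w/4\rfloor$. Then $\mu_J(W)\ge(e-J)/4$.
\end{lemma}

\begin{proof}
\emph{Step 1: tangential projection.}
Let $y\in X$ be general. By Lemma \ref{l:four}(b), $W\not\subset T_y$. Intersect $W$ with $J$ general hyperplanes containing $T_y$ and with $w-J$ general hyperplanes. Let $\nu$ be the number of intersection points outside $T_y$. We claim that
\begin{equation}\label{e:nu}
\nu\ge\tfrac14\deg W .
\end{equation}

Take four general points of $X$, and a resolution of $W$ on which the ideals of their tangent spaces become invertible. There we have $H=A_i+F_i$ for $1\le i\le4$, where $A_i$ is the free divisor class defining the $i$-th tangential projection and $F_i$ is effective. By Lemma \ref{l:four}(b) the $F_i$ have no common point, so $F_1F_2F_3F_4=0$. For $S\subset\{1,2,3,4\}$ put
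\[
\nu_S=H^{w-J|S|}\prod_{i\in S}A_i^J .
\]
These numbers are nonnegative, and they do not increase when $S$ is enlarged. Moreover $\nu_\varnothing=\deg W$ and $\nu_{\{i\}}=\nu$. Since $F_i$ divides $H^J-A_i^J$,
\[
0=H^{w-4J}\prod_{i=1}^4(H^J-A_i^J)=\sum_S(-1)^{|S|}\nu_S .
\]
The four triples $123$, $234$, $134$, $124$ contain the distinct pairs $12$, $23$, $34$, $14$. So the terms with $|S|\ge2$ have nonnegative sum, and \eqref{e:nu} follows.

\emph{Step 2: projection from further points of $X$.}
Let $Z$ be the intersection of $W$ with $w-J$ general hyperplanes. It is irreducible of dimension $J$, and
\[
\mu_J(W)\deg W=\sigma^{n+J+1}\cdot\Sigma_Z .
\]
By Lemma \ref{l:four}(a), $e-1\ge\dim\tau_y(X)>J$. Put $l=e-J$, choose general points $y_1,\dots,y_l\in X$, and let
\[
\Pi_i=\langle\, T_{y_i},\ y_k\ (k\ne i)\,\rangle .
\]
We claim that $\Pi_i$ has codimension $J+1$, and that the projection $Z\dashrightarrow\PP^J$ from $\Pi_i$ has degree $\nu$.

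Indeed, $\tau_{y_i}$ sends $Z$ to a $J$-dimensional cycle of degree $\nu$ in $\PP^{e-1}$. Project successively from the images of the other $l-1$ points. Projection from a general point of a nondegenerate variety preserves its dimension, unless the variety is the whole space. So before each projection the image of $X$ has dimension greater than $J$, and the center lies outside the closure of the image of $Z$. The degree of the cycle is therefore unchanged, which proves the claim.

Consequently, for a general vector $b_i\in\CC^{N+1}$ there are exactly $\nu$ vectors $\hat v\in\widehat Z$ with $\hat v-b_i\in\widehat\Pi_i$. They lie over distinct smooth points $v\in Z\setminus\Pi_i$, and
\begin{equation}\label{e:trans}
\widehat{T_vZ}\oplus\widehat\Pi_i=\CC^{N+1}.
\end{equation}

\emph{Step 3: counting secant lines.}
For small $\varepsilon\neq0$, the vectors $\hat y_i+\varepsilon b_i$ span a linear space $\Lambda_\varepsilon\subset\PP^N$ of codimension $n+J+1=\dim\Sigma_Z$. Fix $i$, and let $\varphi\colon(\CC^{n+1},0)\to(\widehat X,\hat y_i)$ be a local parametrization. Consider the equation
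\[
\varphi(\varepsilon\eta)+\varepsilon\hat v=(\hat y_i+\varepsilon b_i)+\varepsilon\sum_{k\ne i}\lambda_k(\hat y_k+\varepsilon b_k)
\]
in the unknowns $\eta\in\CC^{n+1}$, $\hat v\in\widehat Z$ and $\lambda_k\in\CC$. After we subtract $\hat y_i$ and divide by $\varepsilon$, it extends holomorphically to $\varepsilon=0$, where it reads
\[
\varphi'(0)\eta+\hat v=b_i+\sum_{k\ne i}\lambda_k\hat y_k .
\]
By Step 2 this has $\nu$ solutions, which are nondegenerate by \eqref{e:trans}. They persist as isolated solutions for small $\varepsilon$.

Each solution gives a secant line, joining a point of $Z$ to a point of $X$ near $y_i$, together with a point of $\Lambda_\varepsilon$ on it. Nearby points of $\Sigma_Z$ over $\Lambda_\varepsilon$ give nearby solutions, once the coefficient of $\hat y_i+\varepsilon b_i$ is scaled to $1$. Letting $i$ vary, we find $l\nu$ distinct isolated points in the preimage of $\Lambda_\varepsilon$ in $\Sigma_Z$. Since $\sigma$ is globally generated, their number is at most $\sigma^{n+J+1}\cdot\Sigma_Z$ \cite[\S12.2]{F}. With \eqref{e:nu} this proves the lemma.
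\end{proof}

\begin{proposition}\label{p:Phi}
If $e\ge n-1$, then $\Phi(X)\le 14\,nd\log(5.9\,d/n)<25d^2$.
\end{proposition}

\begin{proof}
Note that $n\le e+1\le d$. The function $x\log(5.9\,d/x)$ is increasing on $(0,d]$, and $24<14\log5.9<25$. So it suffices to show, for each $W$, that
\[
2(w-1)\gamma_2(W)\le14\,d\log(5.9\,d/w).
\]
For $w\le13$ this follows from $\gamma_2(W)\le d$.

Let $w\ge14$ and $J=\lfloor w/4\rfloor\ge3$. Then $e-J\ge\frac34w-1\ge\frac{19}{28}w$, so Lemma \ref{l:low} gives $\mu_J\ge w/5.9$. The sequence $\mu_j$ is nonincreasing by Lemma \ref{l:mu}. It is log-concave by the Khovanskii--Teissier inequalities on $\Sigma_W$ \cite[\S1.6]{L2}. Hence $(\mu_1/\mu_2)^{J-1}\le\mu_1/\mu_J$, and
\[
\gamma_2(W)=\mu_1-\mu_2\le\mu_1\log\frac{\mu_1}{\mu_2}\le\frac d{J-1}\log\frac{5.9\,d}{w}.
\]
Finally, $2(w-1)\le2(4J+2)\le14(J-1)$.
\end{proof}

\section{Curvature of the conormal bundle}

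A Hermitian product on $\CC^{N+1}$ induces metrics on $\cN$, on $M$ and on $\bigwedge^qM$. In this section $c_1$ and $c_2$ denote the resulting Chern \emph{forms} of $\cN$. The curvature $\Theta(E)$ of a Hermitian bundle $E$ is normalized so that its trace represents the first Chern class, and is viewed as a Hermitian form on $T_X\otimes E$. For a real $(1,1)$-form $\chi$, we write $\Theta(E)\ge-\chi$ if $\Theta(E)+\chi\otimes\mathrm{Id}_E$ is Nakano semipositive.

Given a K\"ahler form $\omega$, define the trace of a $(2,2)$-form $\psi$ by
\[
\psi\wedge\frac{\omega^{n-2}}{(n-2)!}=(\tr_\omega\psi)\,\frac{\omega^n}{n!},
\]
and let it be zero if $n=1$.

\begin{lemma}\label{l:curv}
The form $c_2$ is strongly positive. For $1\le q\le e$ and every K\"ahler form $\omega$,
\begin{enumerate}
\item[(a)] $\Theta(\bigwedge^qM)\ge-e\,c_1$;
\item[(b)] $\Theta(\bigwedge^qM)\ge-c_1-\sqrt{\tr_\omega(2c_2)}\;\omega$.
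\end{enumerate}
\end{lemma}

\begin{proof}
We work at one point. The bundle $M$ is a subbundle of a flat trivial bundle. Let $\beta_0,\dots,\beta_n$ be the components of its second fundamental form in an orthonormal basis of the quotient, scaled to match our normalization. They are bilinear forms on $T_X\times M$, and $\Theta(M)=-\sum_r|\beta_r|^2$.

For any bilinear form $\beta$ on $T_X\times M$, let
\[
C_\beta\colon T_X\otimes\textstyle\bigwedge^qM\to\bigwedge^{q-1}M
\]
send $v\otimes m$ to the contraction of $m$ with $\beta(v,\cdot)$. Curvature acts on exterior powers as a derivation, so
\[
\Theta(\textstyle\bigwedge^qM)(u,u)=-\displaystyle\sum_r|C_{\beta_r}u|^2 .
\]
Let $\beta=\sum g_r\beta_r$, where the $g_r$ are independent standard complex Gaussian variables, and let $\EE$ denote expectation. Then
\begin{equation}\label{e:gauss}
\Theta(\textstyle\bigwedge^qM)(u,u)=-\EE\,|C_\beta u|^2 .
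\end{equation}

Fix an orthonormal basis $m_1,\dots,m_e$ of $M$. Put $\theta_k=\beta(\cdot,m_k)$ and $\chi=\sqrt{-1}\sum_k\theta_k\wedge\bar\theta_k$. Up to transposition, the curvature matrix of $\cN$ is $R_{kl}=\EE(\sqrt{-1}\,\theta_k\wedge\bar\theta_l)$. Wick's formula for fourth moments, and the anticommutativity of $1$-forms, give
\begin{equation}\label{e:wick}
\EE\,\chi=c_1,\qquad
\EE\,\chi^2=\sum_{k,l}(R_{kk}\wedge R_{ll}-R_{kl}\wedge R_{lk})=2c_2 .
\end{equation}
In particular $c_2$ is strongly positive.

Now fix a value of $\beta$. By the singular value decomposition there are orthonormal bases $v_i$ of $(T_X,\omega)$ and $m'_k$ of $M$ such that $\beta(v_i,m'_k)=s_i\delta_{ik}$ with $s_i\ge0$. The $s_i^2$ are the eigenvalues of $\chi$, at most $e$ of them are nonzero, and $\tr_\omega\chi^2=\sum_{i\ne k}s_i^2s_k^2$. Write $u=\sum v_i\otimes u_i$. Contraction with a unit covector has norm at most $1$, so
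\[
|C_\beta u|^2\le\Bigl(\sum_i s_i|u_i|\Bigr)^2,\qquad\text{while}\qquad
(\chi\otimes\mathrm{Id})(u,u)=\sum_is_i^2|u_i|^2 .
\]
The Cauchy--Schwarz inequality gives $|C_\beta u|^2\le e\,(\chi\otimes\mathrm{Id})(u,u)$. Taking expectations proves (a).

For (b), apply the Cauchy--Schwarz inequality only to the off-diagonal terms:
\[
\sum_{i\ne k}s_is_k|u_i||u_k|\le\Bigl(\sum_{i\ne k}s_i^2s_k^2\Bigr)^{1/2}|u|^2 .
\]
Thus
\[
|C_\beta u|^2\le(\chi\otimes\mathrm{Id})(u,u)+\sqrt{\tr_\omega\chi^2}\;|u|^2 .
\]
Take expectations, and use \eqref{e:gauss}, \eqref{e:wick} and the concavity of the square root.
\end{proof}

\begin{proposition}\label{p:a}
If $m$ is a positive integer with $m^2>\Phi(X)$, then $a(X)\le d-1+m$.
\end{proposition}

\begin{proof}
Choose a real number $\lambda$ with $\sqrt{\Phi(X)}<\lambda<m$. We first find a K\"ahler form $\omega\in\lambda H$ with $\tr_\omega(2c_2)\le1$. For $n=1$ any form will do.

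For $n\ge2$, let $\rho\in H$ be a K\"ahler form and put $\Psi'=2c_2+\varepsilon(\exp\rho-1)$. For a subvariety $W\subset X$ of dimension $w$,
\[
\int_W(1-\Psi')\exp(\lambda H)\ge\frac{\lambda^w\deg W}{w!}\Bigl(1-\frac{\Phi(X)}{\lambda^2}-\varepsilon\bigl((1+\lambda^{-1})^w-1\bigr)\Bigr).
\]
For small $\varepsilon>0$ this is positive for all $W$, including $W=X$. Add to $\Psi'$ the positive multiple of $\rho^n$ that makes the integral over $X$ zero. The other integrals do not change. Since $c_2$ is closed and strongly positive, Theorem \ref{t:FM} applies. All terms of its equation are nonnegative, so the solution $\omega$ satisfies $\tr_\omega(2c_2)\le1$.

By Lemma \ref{l:curv}(b), $\Theta(\bigwedge^qM)\ge-c_1-\omega$ for all $q$. By Lemma \ref{l:mu}, the class
\[
(d-1+m)H-[c_1+\omega]=\bigl((d-1)H-c_1(\cN)\bigr)+(m-\lambda)H
\]
is ample. So $\cO_X(d-1+m)$ has a metric whose curvature is strictly greater than $c_1+\omega$. With this metric, all the bundles $\bigwedge^qM\otimes\cO_X(d-1+m)$ are Nakano positive.
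\end{proof}

\section{Castelnuovo regularity for smooth varieties of any dimension}

\begin{theorem}\label{t:main}
Let $X\subset\PP^N$ be a smooth nondegenerate variety of dimension $n$, codimension $e$ and degree $d$.
\begin{enumerate}
\item If $e\le n-2$, then $\reg X\le2d+e-1$.
\item If $e\ge n-1$, then $\reg X\le2d-1+\sqrt{14\,nd\log(5.9\,d/n)}$.
\end{enumerate}
In all cases $\reg X\le7d-2$.
\end{theorem}

\begin{proof}
(1) By the Barth--Larsen theorem \cite[\S3.2]{L2}, $H$ generates $\operatorname{Pic}X$. Write $c_1(\cN)=cH$. Lemma \ref{l:curv}(a) gives $a(X)\le ec+1$.

A general curve section $C\subset\PP^{e+1}$ has $K_C=\cO_C(c-2)$. Castelnuovo's genus bound implies $H^1(\cO_C(t))=0$ for $t\ge\lfloor(d-1)/e\rfloor$ (see \cite[\S2]{KP}). Hence $c\le(d-1)/e+1$, and $a(X)\le d+e$. Now apply Proposition \ref{p:red}.

(2) Combine Propositions \ref{p:red}, \ref{p:Phi} and \ref{p:a}, taking $m=\lfloor\sqrt{\Phi(X)}\rfloor+1$.

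The last assertion follows because $e\le d-1$ in case (1), and $m\le5d$ in case (2).
\end{proof}

To pass from $d$ to $d-e+1$, we treat scrolls over curves separately. The argument adapts the linear presentation used in \cite{GLP}.

\begin{lemma}\label{l:scroll}
Suppose that $X=\PP(\cE)$ for a bundle $\cE$ of rank $n\ge1$ on a smooth curve $C$ of genus $g$, with $\cO_X(1)$ the tautological bundle. Then $\reg X\le d-e+g+2$.
\end{lemma}

\begin{proof}
Let $\cR$ be the kernel of the surjection $\cO_C^{N+1}\to\cE$. It has rank $e+1$ and degree $-d$, and $H^0(\cR)=0$.

Let $Q$ be a quotient bundle of $\cR^*$, of rank $r$. It is globally generated, so it is generated by $r+1$ general sections, with kernel $(\det Q)^{-1}$. As $H^0(Q^*)=0$, the dual sequence gives $h^0(\det Q)\ge r+1$, and so $\deg Q\ge r$. Thus the $e+1$ Harder--Narasimhan slopes of $\cR^*$, counted with multiplicity, are at least $1$ and add up to $d$. All slopes of $\cR$ and of $\bigwedge^2\cR$ are therefore at least $-(d-e+1)$.

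Let $A$ be a line bundle of degree $d-e+2g$ on $C$. It is globally generated, and
\[
H^1(A)=H^1(\cR\otimes A)=H^1(\textstyle\bigwedge^2\cR\otimes A)=0,\qquad b:=h^0(A)=d-e+g+1 .
\]
We use the same letters for bundles on $C$ and for their pullbacks to $X$.

The ideal of $X$ in $C\times\PP^N$ has a Koszul resolution by the bundles $\bigwedge^l\cR\boxtimes\cO(-l)$, $1\le l\le e+1\le N$. Twist it by $A$. The vanishing of $H^1(\cR\otimes A)$ shows that
\begin{equation}\label{e:mult}
H^0(A)\otimes H^0(\cO_{\PP^N}(t))\longrightarrow H^0(X,A(t))\quad\text{is onto for } t\ge0 .
\end{equation}
Push the twisted resolution forward to $\PP^N$. The vanishing of $H^1(\bigwedge^2\cR\otimes A)$ gives an exact sequence
\[
U\otimes\cO_{\PP^N}(-1)\to H^0(A)\otimes\cO_{\PP^N}\to A|_X\to0,\qquad U=H^0(\cR\otimes A).
\]
Let $K$ be the kernel of $H^0(A)\otimes\cO_C\to A$. It has rank $b-1$ and determinant $A^{-1}$. On $X$ we get a surjection $U\otimes\cO_X(-1)\to K$. Its Eagon--Northcott complex, twisted by $A(b)$, is a resolution of $\cO_X(b)$ with terms
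\[
F_i=\textstyle\bigwedge^{b-1+i}U\otimes S^iK^*\otimes A(1-i),\qquad i\ge0 .
\]
For $2\le i\le n$, the bundle $F_i$ has no cohomology on the fibers of $X\to C$. Also $H^1(F_1)=0$, because $K^*\otimes A$ is a quotient of a sum of copies of $A$ on the curve $C$. Hence $H^0(F_0)\to H^0(\cO_X(b))$ is onto.

By \eqref{e:mult}, $H^0(F_0)$ is spanned by the elements $u_1\wedge\dots\wedge u_{b-1}\otimes s\ell$, with $u_i\in U$, $s\in H^0(A)$ and $\ell$ a linear form. Regard the $u_i$ as vectors of linear forms. The image of such an element is, up to sign, the restriction of the polynomial $\ell\cdot\det(u_1,\dots,u_{b-1},s)$. So $H^1(\cI_X(b))=0$. Finally, $\cO_X$ is $(d-e)$-regular by \cite[Theorem B]{KP}. Therefore $\reg X\le b+1$.
\end{proof}

\begin{theorem}
Every smooth nondegenerate variety $X\subset\PP^N$ of codimension $e$ and degree $d$ satisfies $\reg X\le28(d-e+1)$.
\end{theorem}

\begin{proof}
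By Theorem \ref{t:main} we may assume that $d>4(d-e+1)$. Then $8<d\le2e$. By Castelnuovo's bound, the sectional genus satisfies $g\le d-e-1$.

Suppose that $n\ge2$ and that $K_X+(n-1)H$ is nef. On a general surface section $S$ we have $K_S\cdot H=2g-2-d<0$. So $S$ has Kodaira dimension $-\infty$, and $K_S^2\le9$. Since $K_S+H$ is nef,
\[
0\le(K_S+H)^2=K_S^2+4g-4-d .
\]
This gives $d\le4g+5\le4(d-e)+1$, a contradiction.

So either $n=1$, or $K_X+(n-1)H$ is not nef. In the second case, adjunction theory \cite[Chapter 7]{BS} shows that $(X,\cO_X(1))$ is a linear space, a quadric, $(\PP^2,\cO(2))$, or a scroll over a curve. The first three have $d\le4$. Hence Lemma \ref{l:scroll} applies in both cases, and
\[
\reg X\le d-e+g+2\le2(d-e)+1 .\qedhere
\]
\end{proof}

\begin{thebibliography}{CCG}

\bibitem[BM]{BM} D. Bayer and D. Mumford, \emph{What can be computed in algebraic geometry?}, in Computational Algebraic Geometry and Commutative Algebra (Cortona, 1991), Cambridge Univ. Press, 1993.

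\bibitem[BE]{BE} R. Beheshti and D. Eisenbud, \emph{Fibers of generic projections}, Compos. Math. 146 (2010).

\bibitem[BS]{BS} M. Beltrametti and A. Sommese, \emph{The Adjunction Theory of Complex Projective Varieties}, de Gruyter, 1995.

\bibitem[BEL]{BEL} A. Bertram, L. Ein and R. Lazarsfeld, \emph{Vanishing theorems, a theorem of Severi, and the equations defining projective varieties}, J. Amer. Math. Soc. 4 (1991).

\bibitem[C]{C} G. Chen, \emph{The J-equation and the supercritical deformed Hermitian--Yang--Mills equation}, Invent. Math. 225 (2021).

\bibitem[CCG]{CCG} L. Chiantini, N. Chiarli and S. Greco, \emph{Bounding Castelnuovo--Mumford regularity for varieties with good general projections}, J. Pure Appl. Algebra 152 (2000).

\bibitem[CH]{CH} A. Conca and J. Herzog, \emph{Castelnuovo--Mumford regularity of products of ideals}, Collect. Math. 54 (2003).

\bibitem[DP]{DP} V. Datar and V. Pingali, \emph{A numerical criterion for generalised Monge--Amp\`ere equations on projective manifolds}, Geom. Funct. Anal. 31 (2021).

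\bibitem[D]{D} J.-P. Demailly, \emph{Complex Analytic and Differential Geometry}, online book, Chapter VII.

\bibitem[DS]{DS} H. Derksen and J. Sidman, \emph{A sharp bound for the Castelnuovo--Mumford regularity of subspace arrangements}, Adv. Math. 172 (2002).

\bibitem[EG]{EG} D. Eisenbud and S. Goto, \emph{Linear free resolutions and minimal multiplicity}, J. Algebra 88 (1984).

\bibitem[FM]{FM} H. Fang and B. Ma, \emph{On a fully nonlinear elliptic equation with differential forms}, Adv. Math. 454 (2024); arXiv:2309.15451.

\bibitem[F]{F} W. Fulton, \emph{Intersection Theory}, 2nd ed., Springer, 1998.

\bibitem[GR]{GR} H. Grauert and O. Riemenschneider, \emph{Verschwindungss\"atze f\"ur analytische Kohomologiegruppen auf komplexen R\"aumen}, Invent. Math. 11 (1970).

\bibitem[GLP]{GLP} L. Gruson, R. Lazarsfeld and C. Peskine, \emph{On a theorem of Castelnuovo, and the equations defining space curves}, Invent. Math. 72 (1983).

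\bibitem[K1]{K1} S. Kwak, \emph{Castelnuovo regularity for smooth subvarieties of dimensions 3 and 4}, J. Algebraic Geom. 7 (1998); arXiv:math/9802013.

\bibitem[K2]{K2} S. Kwak, \emph{Generic projection methods and Castelnuovo regularity of projective varieties}, arXiv:math/9804114.

\bibitem[KP]{KP} S. Kwak and J. Park, \emph{A bound for Castelnuovo--Mumford regularity by double point divisors}, Adv. Math. 364 (2020); arXiv:1406.7404.

\bibitem[L1]{L1} R. Lazarsfeld, \emph{A sharp Castelnuovo bound for smooth surfaces}, Duke Math. J. 55 (1987).

\bibitem[L2]{L2} R. Lazarsfeld, \emph{Positivity in Algebraic Geometry I}, Springer, 2004.

\bibitem[MP]{MP} J. McCullough and I. Peeva, \emph{Counterexamples to the Eisenbud--Goto regularity conjecture}, J. Amer. Math. Soc. 31 (2018).

\bibitem[NP]{NP} W. Niu and J. Park, \emph{A Castelnuovo--Mumford regularity bound for threefolds with rational singularities}, arXiv:2203.04601.

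\bibitem[P]{P} H. Pinkham, \emph{A Castelnuovo bound for smooth surfaces}, Invent. Math. 83 (1986).

\bibitem[R]{R} Z. Ran, \emph{Local differential geometry and generic projections of threefolds}, J. Differential Geom. 32 (1990).

\bibitem[Sk]{Sk} H. Skoda, \emph{Morphismes surjectifs de fibr\'es vectoriels semi-positifs}, Ann. Sci. \'Ecole Norm. Sup. 11 (1978).

\bibitem[So]{So} J. Song, \emph{Nakai--Moishezon criterions for complex Hessian equations}, arXiv:2012.07956.

\bibitem[Z]{Z} F. L. Zak, \emph{Tangents and Secants of Algebraic Varieties}, Transl. Math. Monogr. 127, Amer. Math. Soc., 1993.

\end{thebibliography}

\end{document}
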